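\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lma}{Lemma}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Om}{\Omega}
\newcommand{\SO}{\Sigma_O}
\newcommand{\SH}{\Sigma_H}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\p}{\partial}

\begin{document}

\title{On a Sharp Localized Riemannian Penrose Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om$ be a compact, orientable $3$-manifold of nonnegative scalar curvature, bounded by a mean convex sphere $\SO$ and an outermost minimal surface $\SH$, with area radii $R$ and $R_H$. We prove that if $\SO$ has positive Gauss curvature, then its Brown--York mass is at least $R-\sqrt{R(R-R_H)}$, with equality only for rotationally symmetric regions of a Schwarzschild manifold. This removes the roundness assumption from an inequality of Miao and replaces the known lower bound $R_H/2$ by the optimal one. We also obtain a version that holds for every metric on $\SO$.
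\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an asymptotically flat $3$-manifold of nonnegative scalar curvature whose boundary is an outermost minimal surface. The Riemannian Penrose Inequality, due to Huisken and Ilmanen \cite{HI} for a connected boundary and to Bray \cite{Bray} in general, asserts that
\be\label{RPI}
m_{ADM}(M)\geq\sqrt{\frac{|\p M|}{16\pi}} .
\ee

We study the counterpart of \eqref{RPI} on a finite region. Following Miao \cite{Miao09}, we call a compact, connected, orientable Riemannian $3$-manifold $(\Om,g)$ a {\em body surrounding horizons} if $\p\Om=\SO\sqcup\SH$, where
\begin{enumerate}
\item[(a)] $\SO$ is diffeomorphic to $S^2$;
\item[(b)] $\SH$ is a nonempty minimal surface, possibly disconnected;
\item[(c)] every closed minimal surface in $\Om$ is contained in $\SH$.
\end{enumerate}
Write $\gamma$ for the metric of $\SO$ and $H$ for its outward mean curvature, and set $|\SO|=4\pi R^2$ and $|\SH|=4\pi R_H^2$. If $H>0$, then $\SH$ strictly minimizes area among surfaces enclosing it \cite[Lemma 2]{Miao09}, so $R>R_H$. If $\gamma$ has positive Gauss curvature, it is realized by a convex surface in $\R^3$ \cite{Nirenberg}. With $H_0$ the mean curvature of that surface, the Brown--York mass is
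$$ m_{BY}(\SO)=\frac1{8\pi}\oint_{\SO}(H_0-H)\,d\sigma .$$

Suppose $\Om$ has nonnegative scalar curvature and $H>0$. Theorem 1 of \cite{Miao09} says that if $\gamma$ is {\em round}, then
\be\label{round}
\frac1{8\pi}\oint_{\SO}H\,d\sigma\leq\sqrt{R(R-R_H)} .
\ee
For a general $\gamma$ of positive Gauss curvature, the extension of Shi and Tam \cite{ST} combined with \eqref{RPI} gives
\be\label{old}
m_{BY}(\SO)>\tfrac12R_H ;
\ee
see \cite{MM} and \cite[Theorem 1.3$'$]{LM1}. This bound is never attained, and for round $\gamma$ it is weaker than \eqref{round}.

Let $\Om(R_H,R)$ be the region $\{R_H\leq r\leq R\}$ in the Schwarzschild metric $(1-R_H/r)^{-1}dr^2+r^2g_{S^2}$. Our main result says that this region has the least Brown--York mass among all bodies with the same two areas.

\begin{thm}\label{main}
Let $\Om$ be a body surrounding horizons with nonnegative scalar curvature. If $\SO$ has positive mean curvature and positive Gauss curvature, then
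\be\label{mineq}
m_{BY}(\SO)\geq R-\sqrt{R(R-R_H)} .
\ee
Equality holds if and only if $\Om$ is isometric to $\Om(R_H,R)$.
\end{thm}

For round $\gamma$, \eqref{mineq} is exactly \eqref{round}. Its right side is $\Phi(R)$, where
$$ \Phi(s)=s-\sqrt{s(s-R_H)}=\frac{R_H}{1+\sqrt{1-R_H/s}} $$
decreases strictly from $R_H$ to $R_H/2$ on $[R_H,\infty)$. So \eqref{mineq} always improves \eqref{old}, by a factor of up to $2$. It is the best possible bound in terms of the two areas, since it is attained for every pair $R>R_H$.

Theorem \ref{main} is the case $\lambda\equiv1$ of the next result, which assumes nothing about the Gauss curvature of $\SO$. Define $R_V$ by $\Vol\Om(R_H,R_V)=\Vol\Om$.

\begin{thm}\label{general}
Let $\Om$ be a body surrounding horizons with nonnegative scalar curvature and $H>0$. Let $\lambda\geq1$ be a smooth function on $\SO$ such that $\lambda^2\gamma$ has positive Gauss curvature, and let $\Sigma_\lambda\subset\R^3$ be the convex surface isometric to $\lambda^2\gamma$. Then
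\be\label{gineq}
\frac1{8\pi}\left(\oint_{\Sigma_\lambda}H_0\,d\sigma_\lambda-\oint_{\SO}\lambda H\,d\sigma\right)\geq\max\{\Phi(R),\Phi(R_V)\}.
\ee
The left side equals $\Phi(R)$ if and only if $\lambda\equiv1$ and $\Om$ is isometric to $\Om(R_H,R)$.
\end{thm}

By uniformization, such a $\lambda$ exists for every $\gamma$. Thus \eqref{gineq} is an explicit bound for $\oint H$, with a horizon term, for all boundary metrics. That $\oint H$ is bounded in terms of $\gamma$ was proved by Mantoulidis and Miao \cite{MaM}. Without a lower bound on $H$, even the inequality of Shi and Tam fails \cite{Wang}.

Lu and Miao \cite{LM1} generalized \eqref{round} in a different direction, in dimensions up to seven. They assume that $\SO$ is isometric to a star-shaped, $2$-convex hypersurface with $\mathrm{Ric}(\nu,\nu)\leq0$ in a Schwarzschild manifold, and bound the integral of $H$ weighted by the static potential. Our theorems concern the unweighted integral and need no such embedding. We do not claim that they imply the weighted inequality.

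The proofs in \cite{Miao09,MM,LM1} attach an exterior to $\Om$ and apply \eqref{RPI}. We instead remove the horizon. We choose a surface $S\subset\Om$ by an isoperimetric problem, discard the region inside it, and deform the rest conformally by the solution of a Robin problem. This raises $\frac1{8\pi}\oint H$ by almost $\Phi(R)$, and the positive mass theorem still applies to the result. Since \eqref{RPI} is not used to prove \eqref{mineq}, large coordinate spheres and the limit $m_{BY}\to m_{ADM}$ \cite{FST} give another proof of \eqref{RPI} for any number of horizons.

Several ingredients have earlier sources. The isoperimetric functional is the one underlying Huisken's isoperimetric mass \cite{Huisken,JL}, and isoperimetric surfaces were first applied to \eqref{RPI} by Bray \cite{BrayT}. Herzlich \cite{Herzlich} combined a Robin problem with a positive mass theorem for manifolds with boundary to obtain a non-sharp Penrose inequality. Conformal deformations relate capacity to the Brown--York mass in \cite{MMT}. Our energy estimate adapts the level set method of Bossel \cite{Bossel} and Daners \cite{Daners}.

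Section \ref{review} reviews the results we quote. Section \ref{proof} proves Theorem \ref{general}. Section \ref{disc} discusses the consequences for quasi-local mass.

\section{Review of known results}\label{review}

An {\em asymptotically flat} manifold $M$ will be a complete, connected, orientable $3$-manifold with one end and compact, possibly empty, boundary. We require that $g_{ij}-\delta_{ij}=O_2(|x|^{-1})$ and that the scalar curvature $\Scal$ vanish near infinity. On $\p M$ we use the normal pointing into $M$, and we put
$$\W(\p M)=\oint_{\p M}(H^+)^2\,d\sigma,\qquad H^+=\max\{H,0\}.$$
The metric $u^4g$ has scalar curvature and mean curvature
\be\label{conf}
u^{-5}(\Scal\cdot u-8\Delta u),\qquad u^{-2}(H+4u^{-1}\p_\nu u).
\ee
In particular $\W$ is unchanged if $\p_\nu u=0$ on $\p M$. If $u$ is harmonic near infinity and tends to $1$, then $u=1+a/|x|+O_2(|x|^{-3/2})$ for some $a$, and $m_{ADM}(u^4g)=m_{ADM}(g)+2a$.

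Besides the positive mass theorem \cite{SY}, we use the following results.

\smallskip
\noindent{\bf (A) The Shi--Tam extension} \cite{ST}. Let $\Sigma\subset\R^3$ be a closed surface of positive Gauss curvature and let $h>0$ be a smooth function on it. The exterior of $\Sigma$ carries a scalar flat, asymptotically flat metric that induces the given metric on $\Sigma$, gives $\Sigma$ mean curvature $h$, and has mass at most $\frac1{8\pi}\oint_\Sigma(H_0-h)$.

\smallskip
\noindent{\bf (B) Smoothing of corners} \cite[Proposition 3.1]{Miao02}. Suppose two metrics with $\Scal\geq0$ are joined along a closed surface $\Gamma$, on which they induce the same metric and the same mean curvature. Then the joined metric is the uniform limit, as $\delta\to0$, of metrics $g_\delta$ that agree with it outside the $\delta$-neighborhood of $\Gamma$ and have $\Scal\geq-C$, with $C$ independent of $\delta$. After a further mollification, $g_\delta$ is smooth.

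\smallskip
\noindent{\bf (C) Weak inverse mean curvature flow} \cite{HI}. Let $M$ be asymptotically flat with $\Scal\geq0$ and $\p M\neq\emptyset$. Fill in $\p M$ by handlebodies, and start the weak flow from the strictly minimizing hull of the filling. This gives precompact open sets $D_t$, $t>0$, that contain the closed filling. With $S_t=\p D_t$:
\begin{enumerate}
\item[(i)] $S_t$ is a closed embedded $C^{1,\alpha}$ surface with bounded weak mean curvature, and $|S_t|=ce^t$ with $c>0$;
\item[(ii)] each component of $D_t$ meets the filling, and $M\setminus D_t$ is connected;
\item[(iii)] $\oint_{S_t}H^2\leq\W(\p M)+4\pi\int_0^t\chi(S_\tau)\,d\tau$;
\item[(iv)] the Hawking mass $m_H(S_t)=\sqrt{|S_t|/16\pi}\,\big(1-\frac1{16\pi}\oint_{S_t}H^2\big)$ satisfies $\limsup_{t\to\infty}m_H(S_t)\leq m_{ADM}(M)$.
\end{enumerate}
See Sections 1 and 3, Lemma 4.2, Formula 5.7 and Lemma 7.4 of \cite{HI}. In (iii) we have dropped terms of favorable sign. We have also used that the boundary of the hull is minimal away from $\p M$ and has mean curvature $H=H^+$ almost everywhere on the contact set.

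\smallskip
\noindent{\bf (D) The sharp trace inequality} \cite{Escobar,Beckner}. On the unit ball $\mathbb B\subset\R^3$, every $w\in H^1(\mathbb B)$ satisfies
$$\int_{\mathbb B}|\nabla w|^2+\frac12\oint_{S^2}w^2\geq\sqrt\pi\Big(\oint_{S^2}w^4\Big)^{1/2}.$$

\smallskip
\noindent{\bf (E) The equality case of \eqref{round}} \cite{LM2,LM3}. If a body surrounding horizons has $\Scal\geq0$, round $\gamma$, and $H\equiv\frac2R\sqrt{1-R_H/R}>0$, then it is isometric to $\Om(R_H,R)$.

\smallskip
We also use a standard approximation. A closed embedded $C^{1,\alpha}$ surface with bounded weak mean curvature is of class $W^{2,p}$ for all $p<\infty$. It is therefore the limit in $C^1\cap W^{2,2}$ of smooth surfaces isotopic to it, and their mean curvatures converge in $L^2$.

\section{Proof of Theorem \ref{general}}\label{proof}

We first establish the positive mass theorem that we need. We then construct the surface $S$ and the conformal factor, and finally combine the two.

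\subsection{A positive mass theorem for manifolds with boundary}

The first lemma glues manifolds along boundaries that are only conformally equivalent.

\begin{lma}\label{glue}
Let $(M_+,g_+)$ be asymptotically flat and let $(M_-,g_-)$ be compact, connected and orientable, both with $\Scal\geq0$. Let $M$ be obtained by identifying a component of $\p M_-$ with a component of $\p M_+$. Suppose the metrics induced on this surface $\Gamma$ satisfy $\gamma_+=\lambda^2\gamma_-$ for a smooth $\lambda>0$. Let $H_\pm$ be the mean curvatures of $\Gamma$ for the unit normals $\nu$ pointing from $M_-$ to $M_+$, and assume that
\be\label{form}
q(w):=\int_{M_-}|\nabla w|^2+\frac14\oint_\Gamma(H_--\lambda H_+)w^2\,d\sigma_-\geq0
\ee
for all $w\in H^1(M_-)$. Then, for each $\epsilon>0$, $M$ carries a smooth asymptotically flat metric with $\Scal\geq0$ and mass at most $m_{ADM}(g_+)+\epsilon$, for which $\W(\p M)$ has the same value as for $g_\pm$.
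\end{lma}

\begin{proof}
Consider pairs $(u_-,u_+)$ with $u_-\in H^1(M_-)$, $\nabla u_+\in L^2(M_+)$, $u_+-1\in L^6(M_+)$, and $u_-=\lambda^{1/2}u_+$ on $\Gamma$. We minimize
$$Q=q(u_-)+\int_{M_+}|\nabla u_+|^2\geq0 .$$
By \eqref{form}, a bound on $Q$ bounds $\|\nabla u_+\|_{L^2}$. By the Sobolev and trace inequalities it then bounds the traces in $L^2(\Gamma)$, and hence $\|u_-\|_{H^1}$. As the trace map is compact, a minimizer exists. Taking absolute values, we may assume $u_\pm\geq0$.

The minimizer satisfies $\Delta u_\pm=0$, the Neumann condition on $\p M$, and
\be\label{trans}
\p_\nu u_-+\tfrac14H_-u_-=\lambda^{3/2}\big(\p_\nu u_++\tfrac14H_+u_+\big)\quad\text{on }\Gamma .
\ee
By elliptic regularity for transmission problems, $u_\pm$ is smooth on $M_\pm$ up to the boundary. Since $u_+\to1$ at infinity, $u_+>0$ in the interior of $M_+$. At a zero on $\Gamma$, the Hopf lemma would give $\p_\nu u_+>0$, whereas $\p_\nu u_-\leq0$, contradicting \eqref{trans}. The maximum principle and the Hopf lemma now give $u_\pm>0$ everywhere.

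The metrics $u_\pm^4g_\pm$ have $\Scal\geq0$ and induce the same metric on $\Gamma$. Dividing \eqref{trans} by $u_-^3=\lambda^{3/2}u_+^3$ shows that they give $\Gamma$ the same mean curvature. If $u_+=1+a/|x|+\cdots$, integration by parts gives $Q=-4\pi a$. So $a\leq0$, and the mass has not increased.

Now take $g_\delta$ from (B). Choose a smooth function $0\leq f_\delta\leq C$ that equals $C$ in the $\delta$-neighborhood of $\Gamma$ and vanishes outside the $2\delta$-neighborhood. As $f_\delta\to0$ in every $L^p$, $p<\infty$, for small $\delta$ the problem
$$8\Delta_{g_\delta}w+f_\delta w=0,\qquad \p_\nu w|_{\p M}=0,\qquad w\to1\text{ at infinity}$$
has a positive solution, and its coefficient of $|x|^{-1}$ tends to $0$ with $\delta$ (see \cite[Lemma 3.2]{SY} and \cite[Section 4.1]{Miao02}). By \eqref{conf}, $w^4g_\delta$ has $\Scal\geq0$. Both conformal factors satisfy the Neumann condition on $\p M$, so $\W(\p M)$ is unchanged.
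\end{proof}

For a connected boundary, the next result follows from \cite{HI}; for a spherical one, compare \cite{Herzlich}. We must allow any number of components, of any genus.

\begin{prop}\label{pmt}
Let $M$ be asymptotically flat with $\Scal\geq0$. If $\W(\p M)<16\pi$, then $m_{ADM}(M)\geq0$.
\end{prop}

\begin{proof}
We use induction on $b=\dim H_2(M;\R)$. Because $M$ is connected and noncompact, the components of $\p M$ are linearly independent in $H_2(M;\R)$. If $\p M=\emptyset$, and in particular if $b=0$, the claim is the positive mass theorem.

Suppose $\p M\neq\emptyset$. Take $D_t$ and $S_t$ from (C), and let $M_t=M\setminus D_t$. By (ii), each component of $\overline{D_t}\cap M$ meets $\p M$. Hence $H_3(M,M_t;\R)=0$, and $H_2(M_t;\R)\to H_2(M;\R)$ is injective. Thus $\dim H_2(M_t;\R)\leq b$, the surface $S_t$ has at most $b$ components, and $\chi(S_t)\leq2b$.

If no $S_t$ had a spherical component, then $\chi(S_t)\leq0$ for all $t$. By (i) and (iii) we would get $m_H(S_t)\to\infty$, contradicting (iv). So let $t_0\geq0$ be the infimum of the times at which $S_t$ has a spherical component. At any such time $t$, (iii) gives
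$$\oint_{S_t}H^2\leq\W(\p M)+8\pi b\,(t-t_0),$$
and we choose $t$ so that the right side is less than $16\pi$. Smoothing $S_t$, we obtain an asymptotically flat $M_+\subset M$ with $\W(\p M_+)<16\pi$, with $\dim H_2(M_+;\R)\leq b$, and with a spherical boundary component $\Gamma$.

By uniformization, identify $\Gamma$ with the boundary of the flat ball $M_-=\mathbb B$ so that $\gamma_+=\lambda^2g_{S^2}$. Here $H_-=2$, and by the Cauchy--Schwarz inequality
$$\frac14\oint_{S^2}\lambda H_+w^2\leq\frac14\,\W(\p M_+)^{1/2}\Big(\oint_{S^2}w^4\Big)^{1/2}\leq\sqrt\pi\Big(\oint_{S^2}w^4\Big)^{1/2}.$$
So (D) implies \eqref{form}. Lemma \ref{glue} gives a metric on $M_+\cup\mathbb B$ with $\Scal\geq0$, $\W<16\pi$, and mass at most $m_{ADM}(M)+\epsilon$. Attaching the ball kills the nonzero class $[\Gamma]$, so $\dim H_2(M_+\cup\mathbb B;\R)\leq b-1$. By induction, $m_{ADM}(M)+\epsilon\geq0$ for every $\epsilon>0$.
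\end{proof}

\subsection{An isoperimetric surface and a Robin problem}

Let $\Om$ be as in Theorem \ref{general}, and fix $0<\mu\leq R_H/2$. For $s\geq2\mu$ define
$$N(s)=\sqrt{1-\frac{2\mu}s},\qquad v(s)=\int_{2\mu}^s\frac{4\pi\tau^2}{N(\tau)}\,d\tau,$$
$$k(s)=\frac{1-N(s)}{2s}=\frac{\mu}{s^2(1+N(s))},\qquad F(s)=4\pi s^2k(s).$$
In the Schwarzschild manifold of mass $\mu$, $v(s)$ is the volume between the horizon and the sphere of area radius $s$, and $k$ is the normal derivative of $\log(1+N)$. The function $k$ is positive and decreasing. Since $(sN)'=(1+N^2)/(2N)$, for $s>2\mu$ we have
\be\label{ode}
F'=-\frac{\pi(1-N)^2}{N}=-k^2v' .
\ee

Enlarge $\Om$ to a Riemannian manifold $\hat\Om$ by attaching open collars along $\SO$ and $\SH$, and call the second collar $B$. For $E\subset\Om$ of finite perimeter, let $P(E)=4\pi r(E)^2$ be the perimeter of $E\cup B$ in $\hat\Om$. Thus $r(\emptyset)=R_H$ and $r(\Om)=R$. Since $\SH$ minimizes area among enclosing surfaces, $r(E)\geq R_H$ for all $E$. Set
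$$\G(E)=v(r(E))+\Vol(\Om\setminus E),$$
and define $\rho=\rho_\mu$ by $v(\rho)=\inf\G$. Then $R_H\leq\rho\leq R$, and
\be\label{iso}
v(r(E))\geq v(\rho)-\Vol(\Om\setminus E)\quad\text{for all }E.
\ee

\begin{lma}\label{surface}
Let $\mu<R_H/2$ and $0<\theta<1$. There are a smooth closed surface $S$ in the interior of $\Om$, a compact connected region $W\subset\Om$ with $\p W=S\cup\SO$, and a number $s_0\in(2\mu,\rho]$, such that
\be\label{szero}
v(s_0)=v(\rho)-\Vol W
\ee
and
\be\label{will}
\oint_S\big[(H_S+4\theta k(s_0))^+\big]^2d\sigma<16\pi .
\ee
Here $H_S$ is the mean curvature for the normal pointing into $W$.
\end{lma}

\begin{proof}
The function $v$ is continuous, increasing and unbounded. By compactness and lower semicontinuity of perimeter, $\G$ has a minimizer $E$. Put $r=r(E)\geq R_H>2\mu$.

The derivative of $v(s)$ with respect to the area $4\pi s^2$ is $s/(2N(s))$, which is at least $R_H/2$ for $s\geq R_H$. Minimality therefore gives
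$$P(E)\leq P(E')+\frac2{R_H}\Vol(E\triangle E')\quad\text{for all }E'\subset\Om .$$
Any compactly supported modification of $E\cup B$ in $\hat\Om$ can be made to lie between $B$ and $\Om\cup B$, by taking a union and an intersection. This increases its perimeter by at most a constant times the volume added or removed, as one sees by applying the divergence theorem to a smooth extension, of length at most $1$, of the unit normal of $\p\Om$. So $E\cup B$ minimizes perimeter in $\hat\Om$ up to a constant multiple of the volume changed. By the regularity theory for such sets \cite{Tamanini,Maggi}, its boundary $S_*\subset\Om$ is a closed embedded $C^{1,\alpha}$ surface with bounded weak mean curvature. In particular $S_*$ is of class $W^{2,p}$.

Near any point of $S_*\setminus\SH$, including points of $\SO$, we may push $S_*$ into $E$. For a normal speed $\phi\geq0$, the first variation of $\G$ gives
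$$-\frac r{2N(r)}\oint_{S_*}H_{S_*}\phi+\oint_{S_*}\phi\geq0 .$$
So $H_{S_*}\leq2N(r)/r$ almost everywhere on $S_*\setminus\SH$. On $S_*\cap\SH$, the two surfaces have the same mean curvature almost everywhere, namely $0$. Hence
\be\label{Hbound}
H_{S_*}+4k(r)\leq\frac2r\quad\text{almost everywhere on }S_* .
\ee
As $|S_*|=4\pi r^2$ and $0<4k(r)<2/r$, it follows that
$$\oint_{S_*}\big[(H_{S_*}+4\theta k(r))^+\big]^2\leq4\pi r^2\Big(\frac2r-4(1-\theta)k(r)\Big)^2<16\pi .$$

The complement of $\overline{E\cup B}$ in $\hat\Om$ is connected. Indeed, a component not containing the outer collar could be added to $E$, lowering both terms of $\G$.

Finally, move $S_*$ into the interior of $\Om$ by a short flow along a vector field that points inward on $\p\Om$, and smooth it. This gives smooth surfaces $S_j\to S_*$ in $C^1\cap W^{2,2}$, which bound connected regions $W_j$ with $\SO$. We have $\Vol W_j\to\Vol(\Om\setminus E)=v(\rho)-v(r)$. So for large $j$, \eqref{szero} with $W=W_j$ defines a number $s_0$, which tends to $r$ as $j\to\infty$. Then \eqref{will} holds for $S=S_j$ with $j$ large.
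\end{proof}

Given these data, let $U$ be the smooth solution of
\be\label{robin}
\Delta U=0\ \text{ in }W,\qquad U=1\ \text{ on }\SO,\qquad \p_\nu U=\theta k(s_0)\,U\ \text{ on }S .
\ee
Here $\nu$ points into $W$ along $S$ and out of $W$ along $\SO$. By the maximum principle and the Hopf lemma, $0<U<1$ on $W\setminus\SO$ and $\p_\nu U>0$ on $\SO$.

\begin{prop}\label{flux}
The solution of \eqref{robin} satisfies $\displaystyle\oint_{\SO}\p_\nu U\,d\sigma\geq\theta F(\rho)$.
\end{prop}

\begin{proof}
Integration by parts gives
$$\oint_{\SO}\p_\nu U=\int_W|\nabla U|^2+\theta k(s_0)\oint_SU^2\geq\theta\,\mathcal E,$$
where $\mathcal E=\int_W|\nabla U|^2+k(s_0)\oint_SU^2$. We show that $\mathcal E\geq F(\rho)$.

For $t\in[0,1]$, let $W_t=\{U>t\}$ and define $s(t)$ by
$$v(s(t))=v(\rho)-\Vol W_t .$$
Level sets of a nonconstant harmonic function have zero volume, so $s(t)$ is continuous. It increases from $s(0)=s_0$ to $s(1)=\rho$. Put
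$$a_1(t)=|\{U=t\}|,\qquad a_2(t)=|S\cap\{U>t\}| .$$
For almost every $t$, we have $P(\Om\setminus W_t)\leq a_1(t)+a_2(t)$. Applying \eqref{iso} to $\Om\setminus W_t$ gives $r(\Om\setminus W_t)\geq s(t)$, and so
\be\label{areas}
a_1(t)+a_2(t)\geq4\pi s(t)^2 .
\ee

Let $\kappa(t)=k(s(t))\leq k(s_0)$. From
$$|\nabla U|^2\geq2U\kappa(U)|\nabla U|-U^2\kappa(U)^2$$
and the coarea formula,
$$\int_W|\nabla U|^2\geq\int_0^12t\kappa(t)a_1(t)\,dt-\int_0^1t^2\kappa(t)^2\,d[v(s(t))].$$
The last term is a Stieltjes integral. By \eqref{ode}, $-\kappa^2\,d[v(s(t))]=d[F(s(t))]$. Also
$$k(s_0)\oint_SU^2=k(s_0)\int_0^12t\,a_2(t)\,dt\geq\int_0^12t\kappa(t)a_2(t)\,dt .$$
Adding these inequalities and using \eqref{areas}, we obtain
$$\mathcal E\geq\int_0^12tF(s(t))\,dt+\int_0^1t^2\,d[F(s(t))]=\Big[t^2F(s(t))\Big]_0^1=F(\rho).\qedhere$$
\end{proof}

\subsection{Application of the positive mass theorem}

Write $\mathcal M$ for the left side of \eqref{gineq}. Fix $\mu<R_H/2$ and $\theta\in(0,1)$, and let $M_-=(W,U^4g)$. By \eqref{conf} and \eqref{robin}, $M_-$ has $\Scal\geq0$. Its boundary component $\SO$ has metric $\gamma$ and mean curvature
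$$H_-=H+4\p_\nu U>0 .$$
By \eqref{conf} and \eqref{will}, the rest of its boundary satisfies $\W(S)<16\pi$.

Let $M_+$ be the extension of $\Sigma_\lambda$ given by (A) with $h=H_-/\lambda$. Then $H_--\lambda H_+=0$, so \eqref{form} holds. Lemma \ref{glue} and Proposition \ref{pmt} show that $m_{ADM}(M_+)+\epsilon\geq0$ for all $\epsilon>0$. Since $d\sigma_\lambda=\lambda^2d\sigma$, we get
$$0\leq m_{ADM}(M_+)\leq\frac1{8\pi}\oint_{\Sigma_\lambda}\Big(H_0-\frac{H_-}\lambda\Big)d\sigma_\lambda=\mathcal M-\frac1{2\pi}\oint_{\SO}\lambda\,\p_\nu U\,d\sigma .$$
Now use $\lambda\geq1$, $\p_\nu U>0$ and Proposition \ref{flux}, and let $\theta\to1$. This gives
$$\mathcal M\geq\frac{F(\rho_\mu)}{2\pi}=\rho_\mu-\sqrt{\rho_\mu(\rho_\mu-2\mu)} .$$

Let $\rho_*$ be the value of $\rho_\mu$ at $\mu=R_H/2$. The function $v$ is jointly continuous in $(\mu,s)$ and strictly increasing in $s$. Testing $\G$ with a fixed $E$ therefore shows that $\limsup\rho_\mu\leq\rho_*$ as $\mu\uparrow R_H/2$. As $\Phi$ is decreasing, we conclude that
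\be\label{best}
\mathcal M\geq\Phi(\rho_*).
\ee
For $\mu=R_H/2$, we have $\G(\Om)=v(R)$ and $\G(\emptyset)=\Vol\Om=v(R_V)$. So $\rho_*\leq\min\{R,R_V\}$, and \eqref{gineq} follows.

Suppose now that $\mathcal M=\Phi(R)$, and keep $\mu=R_H/2$. By \eqref{best} and the strict monotonicity of $\Phi$, we have $\rho_*=R$. This means that $E=\Om$ minimizes $\G$. Because $R>R_H$, the function $v$ is smooth near $R$. Pushing $\SO$ inward, as in Lemma \ref{surface}, gives
$$H\leq\frac{2N(R)}R\quad\text{on }\SO .$$
Let $R_\lambda\geq R$ be the area radius of $\Sigma_\lambda$. The Cauchy--Schwarz inequality gives $\oint_{\SO}\lambda\,d\sigma\leq4\pi RR_\lambda$. Minkowski's inequality gives $\oint_{\Sigma_\lambda}H_0\geq8\pi R_\lambda$, with equality only for a round sphere. Hence
$$\mathcal M\geq R_\lambda(1-N(R))\geq R(1-N(R))=\Phi(R),$$
and equality must hold at each step. So $\lambda\equiv1$, $\gamma$ is round, and $H\equiv2N(R)/R$. By (E), $\Om$ is isometric to $\Om(R_H,R)$.

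Conversely, for $\Om(R_H,R)$ and $\lambda\equiv1$ we have $\mathcal M=R(1-N(R))=\Phi(R)$. This proves Theorems \ref{general} and \ref{main}. \hfill$\Box$

\section{Some discussion}\label{disc}

Let $\Om$ be as in Theorem \ref{main}, and write
$$\Lambda=\frac1{8\pi}\oint_{\SO}H_0\,d\sigma,\qquad\mathcal H=\frac1{8\pi}\oint_{\SO}H\,d\sigma .$$
In \cite[Section 4]{Miao09}, Miao proposed the quasi-local mass
$$m_2(\SO)=\frac{\Lambda^2-\mathcal H^2}{2\Lambda}=m_{BY}-\frac{m_{BY}^2}{2\Lambda},$$
and showed that it lies between the Hawking and Brown--York masses. Theorem \ref{main} suggests a smaller quantity,
$$m_*(\SO)=d-\frac{d^2}{2R},\qquad d=\min\{m_{BY}(\SO),R\}.$$
Both satisfy the Penrose inequality.

\begin{thm}
Under the assumptions of Theorem \ref{main},
$$m_{BY}(\SO)\geq m_2(\SO)\geq m_*(\SO)\geq\max\left\{\sqrt{\frac{|\SH|}{16\pi}},\ m_H(\SO)\right\}.$$
\end{thm}

\begin{proof}
The first inequality is clear. For $c>0$, the function $f_c(x)=x-x^2/(2c)$ is increasing for $x\leq c$. We have $d\leq m_{BY}\leq\Lambda$, and $R\leq\Lambda$ by Minkowski's inequality. So
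$$m_2=f_\Lambda(m_{BY})\geq f_\Lambda(d)\geq f_R(d)=m_* .$$
Theorem \ref{main} gives $d\geq\Phi(R)$, so $m_*\geq f_R(\Phi(R))=R_H/2$. Finally, $d\geq R-\mathcal H$, so $m_*\geq(R^2-\mathcal H^2)/(2R)$. This is at least $m_H(\SO)$ by the Cauchy--Schwarz inequality.
\end{proof}

Two questions remain open. First, for a fixed non-round $\gamma$ the inequality \eqref{mineq} is strict, and we have not determined the best bound in terms of the whole metric $\gamma$ and $R_H$. Second, we do not know whether the analogue of Theorem \ref{main} holds in higher dimensions. Our proof of Proposition \ref{pmt} rests on the Gauss--Bonnet and uniformization theorems.

\begin{thebibliography}{99}

\bibitem{Beckner} W. Beckner, Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality, {\em Ann. of Math.} 138 (1993), 213--242.

\bibitem{Bossel} M.-H. Bossel, Membranes \'elastiquement li\'ees: extension du th\'eor\`eme de Rayleigh--Faber--Krahn et de l'in\'egalit\'e de Cheeger, {\em C. R. Acad. Sci. Paris S\'er. I} 302 (1986), 47--50.

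\bibitem{BrayT} H. L. Bray, {\em The Penrose inequality in general relativity and volume comparison theorems involving scalar curvature}, thesis, Stanford University, 1997.

\bibitem{Bray} H. L. Bray, Proof of the Riemannian Penrose inequality using the positive mass theorem, {\em J. Differential Geom.} 59 (2001), 177--267.

\bibitem{Daners} D. Daners, A Faber--Krahn inequality for Robin problems in any space dimension, {\em Math. Ann.} 335 (2006), 767--785.

\bibitem{Escobar} J. F. Escobar, Sharp constant in a Sobolev trace inequality, {\em Indiana Univ. Math. J.} 37 (1988), 687--698.

\bibitem{FST} X.-Q. Fan, Y. Shi and L.-F. Tam, Large-sphere and small-sphere limits of the Brown--York mass, {\em Comm. Anal. Geom.} 17 (2009), 37--72.

\bibitem{Herzlich} M. Herzlich, A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds, {\em Comm. Math. Phys.} 188 (1997), 121--133.

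\bibitem{Huisken} G. Huisken, An isoperimetric concept for mass and quasilocal mass, {\em Oberwolfach Rep.} 3 (2006), 87--88.

\bibitem{HI} G. Huisken and T. Ilmanen, The inverse mean curvature flow and the Riemannian Penrose inequality, {\em J. Differential Geom.} 59 (2001), 353--437.

\bibitem{JL} J. L. Jauregui and D. A. Lee, Lower semicontinuity of mass under $C^0$ convergence and Huisken's isoperimetric mass, {\em J. Reine Angew. Math.} 756 (2019), 227--257.

\bibitem{LM1} S. Lu and P. Miao, Minimal hypersurfaces and boundary behavior of compact manifolds with nonnegative scalar curvature, {\em J. Differential Geom.} 113 (2019), 519--566.

\bibitem{LM2} S. Lu and P. Miao, Variation and rigidity of quasi-local mass, {\em Adv. Theor. Math. Phys.} 23 (2019); arXiv:1802.10070.

\bibitem{LM3} S. Lu and P. Miao, Rigidity of Riemannian Penrose inequality with corners and its implications, {\em J. Funct. Anal.} 281 (2021); arXiv:2010.07963.

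\bibitem{Maggi} F. Maggi, {\em Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.

\bibitem{MaM} C. Mantoulidis and P. Miao, Total mean curvature, scalar curvature, and a variational analog of Brown--York mass, arXiv:1604.00927.

\bibitem{MMT} C. Mantoulidis, P. Miao and L.-F. Tam, Capacity, quasi-local mass, and singular fill-ins, {\em J. Reine Angew. Math.} 768 (2020), 55--92.

\bibitem{MM} S. McCormick and P. Miao, On a Penrose-like inequality in dimensions less than eight, {\em Int. Math. Res. Not.} 2019, no. 7, 2069--2084.

\bibitem{Miao02} P. Miao, Positive mass theorem on manifolds admitting corners along a hypersurface, {\em Adv. Theor. Math. Phys.} 6 (2002), 1163--1182.

\bibitem{Miao09} P. Miao, On a localized Riemannian Penrose inequality, {\em Comm. Math. Phys.} 292 (2009), 271--284; arXiv:0901.2697.

\bibitem{Nirenberg} L. Nirenberg, The Weyl and Minkowski problems in differential geometry in the large, {\em Comm. Pure Appl. Math.} 6 (1953), 337--394.

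\bibitem{SY} R. Schoen and S.-T. Yau, On the proof of the positive mass conjecture in general relativity, {\em Comm. Math. Phys.} 65 (1979), 45--76.

\bibitem{ST} Y. Shi and L.-F. Tam, Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature, {\em J. Differential Geom.} 62 (2002), 79--125.

\bibitem{Tamanini} I. Tamanini, Boundaries of Caccioppoli sets with H\"older-continuous normal vector, {\em J. Reine Angew. Math.} 334 (1982), 27--39.

\bibitem{Wang} Z. Wang, Unbounded total mean curvature with prescribed boundary metric, arXiv:2611.04762.

\end{thebibliography}

\end{document}
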